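\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\FT}{\mathcal{F}^{\leq T}}
\newcommand{\Avg}{\mathop{\mathrm{Avg}}}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\mathfrak{d}}

\title{Odd hyperelliptic curves have boundedly many unexpected points of low degree on average}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Order by height the hyperelliptic curves over $\Q$ of genus $g\geq 2$ with a marked rational Weierstrass point. We prove that, if $g\geq 3d-2$, the average number of algebraic points of degree at most $d$ not pulled back from the projective line is bounded. In particular, the average number of unexpected quadratic points is bounded exactly when $g\geq 4$. The proof combines the Selmer group average of Bhargava--Gross with a gap principle for Galois orbits that tolerates arbitrary bad reduction and a Vojta inequality for many points.
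\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A hyperelliptic curve $y^2=f(x)$ over $\Q$ always has infinitely many quadratic points, since one may choose $x\in\Q$ and take a square root. An algebraic point $(x,y)$ is called \emph{unexpected} if no square root is needed, that is, if $y\in\Q(x)$. Every affine point of odd degree is unexpected. By Faltings's theorem on subvarieties of abelian varieties \cite{faltings}, there are only finitely many unexpected points of a given degree once the genus is large enough. For quadratic points, genus at least $4$ suffices.

How many such points does a curve have on average? For rational points much is known. Consider curves of genus $g$ with a rational Weierstrass point. Poonen--Stoll \cite{poonenstoll} showed that for large $g$ most have no other rational point. Alp\"oge \cite{alpoge2} bounded the average number of rational points for $g=2$, and Yu--Yuan--Zhou \cite{yyz} recently did so for every $g\geq 2$.

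In higher degree the statistical results have concerned a positive proportion of the family. Gunther--Morrow \cite{gunthermorrow} bounded the number of unexpected points on a positive proportion of these curves, under a transversality hypothesis. Laga--Swaminathan \cite{lagaswaminathan} proved that for $g\geq 4$ a positive proportion have no unexpected quadratic points. Viray--Vogt \cite{virayvogt} discuss the average number of isolated points in their survey. The methods used so far are variants of Chabauty's, which require small Mordell--Weil rank, whereas an average must account for every curve. In this paper we bound the average in every degree up to $(g+2)/3$.

To state the result, fix $g\geq 2$ and put $n:=2g+1$. Each curve in question has a unique equation
$$C_f:\ y^2=f(x)=x^n+c_2x^{n-2}+\cdots+c_n$$
with $c_i\in\Z$, with $\Delta:=\mathrm{disc}(f)\neq 0$, and with no prime $p$ satisfying $p^{2i}\mid c_i$ for all $i$. Let $\FT$ be the set of such $f$ with $|c_i|\leq T^i$ for all $i$. It contains a positive proportion of the lattice points of this box. Put
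$$N_d(f):=\#\{(x,y)\in\Qbar^2 : y^2=f(x),\ y\in\Q(x),\ [\Q(x):\Q]\leq d\}.$$

\begin{thm}\label{main}
Let $d\geq 1$ and $g\geq\max(2,3d-2)$. There is an $s=s(g)>1$ such that
$$\limsup_{T\to\infty}\Avg_{f\in\FT}\left(N_d(f)^s\right)<\infty.$$
In particular the average of $N_d$ is bounded.
\end{thm}

A linear condition on $g$ is necessary: for $d\geq 2$ and $g=2d-1$ some curves have $N_d=\infty$. We do not treat the range $2d\leq g<3d-2$. For $d=2$ that range is empty, and we get a complete answer.

\begin{cor}\label{quadratic}
Let $g\geq 2$. The average over $\FT$ of the number of unexpected quadratic points is bounded as $T\to\infty$ if and only if $g\geq 4$.
\end{cor}

The main step is a bound for individual curves. Let $P$ be an affine algebraic point whose $x$-coordinate has primitive minimal polynomial $a_0\prod_i(X-x_i)\in\Z[X]$, and put
$$\mathsf{M}_T(P):=|a_0|\prod_i\max(T,|x_i|).$$
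Call $P$ \emph{small} if $\mathsf{M}_T(P)<T^{g+1/4}$. Let $r(f)$ be the Mordell--Weil rank of the Jacobian of $C_f$, let $\tau$ be the divisor function, and put
$$\Delta^\flat:=\prod_{p^2\mid\Delta}p^{v_p(\Delta)},\qquad W(f):=\tau(\Delta^\flat)\left(1+\left|\log\frac{T^{n(n-1)}}{|\Delta|}\right|\right).$$

\begin{thm}\label{pointwise}
Let $e\geq 1$ and $g\geq\max(2,3e-2)$. There are constants $\lambda<2$, $A$ and $T_0$, depending only on $g$, with the following property. For $T\geq T_0$ and every $f\in\FT$, the number of unexpected points of degree $e$ on $C_f$ that are not small is
$$\ll_g W(f)^A\,\lambda^{r(f)}.$$
\end{thm}

Section \ref{prelim} fixes notation, collects the results we use, and outlines the argument. Section \ref{pointwiseproof} proves Theorem \ref{pointwise}. Section \ref{mainproof} counts the small points and deduces Theorem \ref{main} and Corollary \ref{quadratic}.

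\section{Notation, earlier results, and plan of the argument}\label{prelim}

\subsection{Notation}

Implied constants may depend on $g$, and $T$ is always large in terms of $g$. We write $C=C_f$, with Jacobian $J$, hyperelliptic involution $\iota$, and point at infinity $\infty$. A divisor $D$ is identified with the class of $D-(\deg D)\infty$ in $J(\Qbar)\otimes\R$. Let $\Theta$ be the symmetric theta divisor based at $\infty$. We normalize the N\'eron--Tate pairing by $|z|^2=\langle z,z\rangle=2\hat h_\Theta(z)$. The absolute logarithmic Weil height is denoted by $h$.

For each place $v$ of $\Q$ fix an embedding $\Qbar\subset\C_v$. Put $T_\infty:=T$ and $T_p:=1$. Put $\eps_v:=1$ for $v\in\{2,\infty\}$ and $\eps_v:=0$ otherwise, so that an error $O(\eps_v)$ vanishes at odd primes. For an affine point $P$ defined over a number field $K$, let
$$R_v(P):=\max(T_v,|x(P)|_v),\qquad \eta(P):=\frac{1}{[K:\Q]}\sum_v\sum_{\gamma:K\to\Qbar}\log R_v(P^\gamma).$$
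Then $\eta(P)\geq\log T$ and $0\leq\eta(P)-h(x(P))\leq\log T$. If $P$ is unexpected of degree $e$, then $\log\mathsf{M}_T(P)=e\eta(P)$, and the $e$ conjugates of $P$ have distinct $x$-coordinates. Their sum is a rational divisor $D$, which we call the \emph{orbit} of $P$, and we put $\eta(D):=\eta(P)$. The complex roots of $f$ have modulus at most $2T$, so Weierstrass points of degree at most $g$ are small.

\subsection{Earlier results}

The statistical input is the following.

\begin{thm}[Bhargava--Gross \cite{bhargavagross}]\label{bg}
The average size of the $2$-Selmer group of $J$ over $\FT$ tends to $3$. In particular $\Avg_{f\in\FT}(2^{r(f)})\ll 1$.
\end{thm}

The uniform Mordell--Lang theorem of Gao--Ge--K\"uhne \cite{ggk} bounds the number of isolated points by $c(g)^{1+r(f)}$, with no control on $c(g)$. To use Theorem \ref{bg} one needs an exponential base of at most $2$. Yu--Yuan--Zhou \cite{yyz} obtain such a base for rational points. Ours will come from the next result.

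\begin{thm}[Rogers \cite{rogers}]\label{rogers}
Let $0<\kappa<1$ and $\lambda>(1-\kappa)^{-1/2}$. For $r\geq 1$, the space $\R^r$ is covered by $O_{\kappa,\lambda}(\lambda^r)$ cones $\{z:\langle z,u\rangle\geq\sqrt{\kappa}\,|z|\}$ with $|u|=1$.
\end{thm}

For points of large height we use two further tools.

\begin{thm}[Demailly \cite{demailly}]\label{morse}
Let $L$ be a hermitian line bundle on a compact complex manifold of dimension $M$. Let $Y$ be the set where the form $c_1(L)$ is nondegenerate with at most one negative eigenvalue. Then, as $k\to\infty$,
$$h^0(kL)\geq\frac{k^M}{M!}\int_Yc_1(L)^M-o(k^M).$$
\end{thm}

The \emph{index} of a function at a point, with weights $d_1,\ldots,d_M$, is the least value of $\sum j_i/d_i$ over the multi-indices $j$ for which the $j$-th Taylor coefficient is nonzero.

\begin{lem}[Roth; {\cite[Lemma 6.3.7]{bombierigubler}}]\label{roth}
Let $0\neq F\in\Qbar[x_1,\ldots,x_M]$ have partial degrees at most $d_i\geq 1$. Let $\xi\in\Qbar^M$ and $0<\delta\leq\frac12$. Suppose that $d_{i+1}\leq\delta d_i$ for $i<M$ and that $\min_i d_ih(\xi_i)\geq\delta^{-1}(h(F)+4Md_1)$. Then the index of $F$ at $\xi$ with weights $d_i$ is at most $2M\delta^{1/2^{M-1}}$.
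\end{lem}

\subsubsection*{Heights in the family}
Consider the parameter space $\{\Delta\neq0\}\subset\mathbb{A}^{2g}_\Q$. By spreading out and Noetherian induction, it is a finite union of locally closed affine strata, over each of which we have:
\begin{itemize}
\item an embedding of $J$ in projective space by $|4\Theta|$, with coordinates $z_l$;
\item polynomials in $x,y$ representing $C\to J$ on a dense open subset of each fibre;
\item quartic forms, with no common zero on $J$, representing doubling;
\item for any given $M$, finitely many systems of multihomogeneous forms which between them represent the sum $J^M\to J$ everywhere.
\end{itemize}
The coefficients are regular functions on the stratum, so their values at $f\in\FT$ have height $O(\log T)$, with a constant depending on $M$ in the last item. The Silverman--Tate theorem \cite[Theorem A]{silverman} and the relation $4\Theta|_C\sim 4g\cdot\infty$ give
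\begin{equation}\label{heights}
h(z)=2|z|^2+O(\log T),\qquad |P|^2=g\,\eta(P)+O(\log T)
\end{equation}
for all $z\in J(\Qbar)$ and all affine $P\in C(\Qbar)$.

\subsubsection*{Local pairings}
Let $C_v^{\mathrm{an}}$ be the Riemann surface or Berkovich curve of $C$ over $\C_v$. For an affine point $P$, let $G_v(P,\cdot)$ be the function which is harmonic away from $P$ and $\infty$, has singularity $-\log|z|_v$ in a local coordinate $z$ at $P$, and satisfies
$$G_v(P,Q)+\tfrac12\log|x(Q)|_v\to0\qquad(Q\to\infty).$$
This is N\'eron's local pairing of $P-\infty$ and $Q-\infty$ relative to the local parameter $t:=x^g/y$ at $\infty$. We extend it bilinearly to divisors and measures. The following facts are standard; see Gross \cite{gross} for local pairings and Thuillier \cite{thuillier} for non-Archimedean potential theory.
\begin{enumerate}
\item[(G1)] $G_v$ is symmetric and $\iota$-invariant, and $G_v(P,Q)+G_v(\iota P,Q)=-\log|x(P)-x(Q)|_v$.
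\item[(G2)] For distinct affine $P,Q\in C(K)$ we have $\langle P,Q\rangle=-\frac1{[K:\Q]}\sum_v\sum_\gamma G_v(P^\gamma,Q^\gamma)$.
\item[(G3)] If $p$ is odd and $p^2\nmid\Delta$, the Weierstrass model over $\Z_p$ is regular with integral special fibre. For disjoint effective divisors $E,E'$ over $\Q_p$ supported on integral points, $G_p(E,E')$ is then $\log p$ times the intersection number of their closures.
\item[(G4)] Let $B$ be a relatively compact open disc in $C_v^{\mathrm{an}}\setminus\{\infty\}$ and let $P\in B$. Let $\mu$ be harmonic measure on $\partial B$ as seen from $P$; for finite $v$ this is the point mass at the unique boundary point. Then $G_v(P,\cdot)-G_v(\mu,\cdot)$ is the nonnegative Green's function of $B$ with pole at $P$, extended by zero.
\item[(G5)] If $\nu$ is a real linear combination of such measures with total mass zero, then $G_v(\nu,\nu)$ is a fixed positive multiple of the Dirichlet energy of $G_v(\nu,\cdot)$. In particular it is nonnegative.
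\end{enumerate}

\subsection{Plan of the proof}

We use the framework of Alp\"oge \cite{alpoge1,alpoge2}: count small points directly across the family, and bound the rest by an exponential in the rank whose base is small enough to be averaged. By Theorem \ref{rogers}, a base below $2$ requires us to control the orbits in a cone with $\kappa<\frac34$.

For orbits of comparable height we need a gap principle like Mumford's \cite{mumford}. Applied to all pairs of conjugates, his inequality suggests that the cosine of the angle between two orbits is at most $e/(g-e+1)\leq\frac23$. But the usual error terms swamp this for points of moderate height. As in Helfgott--Venkatesh \cite{helfgottvenkatesh}, we sort points by their positions at bad places. Sorting at all bad primes would cost a power of $\log T$ on average, so we sort only at $2$, at $\infty$, and at the primes whose square divides $\Delta$. We then show that the total error is at most $\frac5{96}n(n-1)\log T+O(1)$. This is just small enough for the gap principle to begin before the direct count stops.

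For orbits of very different heights, Vojta's inequality for two points has cosine bound about $1/\sqrt g$, which would restrict $e$ to be $O(\sqrt g)$. We prove an inequality for many points with constant about $1/g$, uniformly in the family. The use of many factors goes back to Faltings \cite{faltings} and, for algebraic points on curves, to Vojta \cite{vojta}. Our proof follows Bombieri's method \cite{bombieri}, with Theorem \ref{morse} supplying the sections.

\section{Proof of Theorem \ref{pointwise}}\label{pointwiseproof}

Throughout this section $g\geq\max(2,3e-2)$, and all orbits are orbits of unexpected points of degree $e$ that are not small. Such an orbit $D$ is disjoint from $\iota D$.

\subsection{A lower bound for the local pairing}

\begin{lem}\label{star}
For distinct affine points $P,Q$,
$$G_v(P,Q)\geq-\tfrac12\log\max(R_v(P),R_v(Q))-O(\eps_v).$$
\end{lem}

\begin{proof}
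Let $v$ be finite. The region $B_\infty=\{|x|>1\}$ is an open disc with coordinate $t$, and $|t|=|x|^{-1/2}$ there. If $P\notin B_\infty$, then $G_v(P,\cdot)-\log|t|$ is harmonic on $B_\infty$, hence constant, hence zero. So $G_v(P,\cdot)$ vanishes at the boundary point of $B_\infty$, and it is nonnegative outside $B_\infty$ by the minimum principle. By symmetry it remains to treat $P,Q\in B_\infty$. In that case the same reasoning gives
$$G_v(P,Q)=\log\left|\frac{t(P)t(Q)}{t(P)-t(Q)}\right|\geq\log\min(|t(P)|,|t(Q)|).$$

Let $v=\infty$ and put $a:=x(P)$. Dividing the coordinate $x$ by $\rho>0$, and rescaling $y$ accordingly, increases $G_v$ by $\frac12\log\rho$. Taking $\rho=2R_\infty(P)$, we may assume that $a$ and the roots of $f$ lie in the closed unit disc. We must then show that $2G_v(P,Q)\geq-\log^+|x(Q)|-O(1)$.

Put $u:=G_v(P,\cdot)-G_v(\iota P,\cdot)$, so that $2G_v(P,\cdot)=u-\log|x-a|$ by (G1). If $P=\iota P$ we are done. Otherwise $u$ is odd under $\iota$, is harmonic away from $P$ and $\iota P$, and vanishes at $\infty$. Thus $|u|$ is a function of $x$, and $|u|+\log|x-a|$ is subharmonic on $\C$. Let $m(\varrho):=\max_{|x|=\varrho}|u|$. The maximum principle gives $m(2)\leq m(32)+\log33$. The part of $C$ over $|x|>1$ is a disc with coordinate $x^{-1/2}$, so the harmonic Schwarz lemma gives $m(32)\leq m(2)/\pi$. Hence $m(2)\ll1$. Applying the maximum principle on both sides of $|x|=2$, we get $|u|+\log|x-a|\leq\log^+|x|+O(1)$, as required.
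\end{proof}

By (G2) and Lemma \ref{star}, distinct points $P,P'$ in an orbit $D$ satisfy $\langle P,P'\rangle=-\langle\iota P,P'\rangle\geq-\eta(D)-O(1)$. With \eqref{heights} this yields
\begin{equation}\label{size}
e(g-e+1)\eta(D)-O(\log T)\leq|D|^2\ll\eta(D).
\end{equation}

\subsection{Sorting the orbits into types}

Let $S$ consist of $2$, $\infty$, and the primes $p$ with $p^2\mid\Delta$. Put $\dd_v:=\log(T_v^{n(n-1)}/|\Delta|_v)$, so that $\sum_v\dd_v=n(n-1)\log T$.

In this subsection we divide the coordinate $x$ by $T$ when $v=\infty$. The roots of $f$ then have modulus at most $2$, and at every place $\dd_v=-\sum_{w\neq w'}\log|w-w'|_v$, the sum being over ordered pairs of roots. Call a point \emph{near} at $v$ if $|x|_v\leq1$ for finite $v$, or $|x|\leq4$ for $v=\infty$. Otherwise call it \emph{far}.

Let $v\in S$. Put $\theta:=|4|_v$ if $v$ is finite and $\theta:=\frac12$ if $v=\infty$, so that $\sqrt{1+z}$ is analytic on $|z|<\theta$. Let $P$ be a near point with $y(P)\neq0$. Let $w$ be a root closest to $x(P)$, let $\rho:=|x(P)-w|$, and let $s(w)$ be the distance from $w$ to the nearest other root. We attach to $P$ a radius $s_P$ and an open disc $B(P)\subset C_v^{\mathrm{an}}$.
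\begin{enumerate}
\item[(a)] If $\rho<\theta^2s(w)$, put $s_P:=\theta s(w)$, and let $B(P)$ be the preimage of $\{|x-w|<s_P\}$. This is a disc with coordinate $\sqrt{x-w}$.
\item[(b)] Otherwise put $s_P:=\theta\rho$, and let $B(P)$ be the sheet containing $P$ over $\{|x-x(P)|<s_P\}$.
\end{enumerate}
Let $\mu_P$ be harmonic measure on $\partial B(P)$ as seen from $P$. Then $\mu_{\iota P}=\iota\mu_P$.

Next we define the \emph{cell} of a near point $P$ of degree $e$.

For $v=p$, the cell is the boundary point of $B(P)$. It is one of at most two points above the point of the Berkovich line given by the closed disc of radius $s_P$ about $x(P)$. The radius lies between $\theta^3|\Delta|_p$ and $1$, and $\log_ps_P$ has bounded denominator. For odd $p$ the closed disc contains a root of $f$. For $p=2$ it lies in a disc of radius $4s_P$ about a root, and $x(P)$ lies in one of finitely many extensions of $\Q_2$. In both cases there are $O(1+v_p(\Delta))$ cells.

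For $v=\infty$, the cell in case (a) is the root $w$. The values of $x$ in case (b) satisfy $\exp(-\dd_\infty/2)\ll\rho\ll1$. Working in dyadic annuli about the roots, cover them by $O(1+|\dd_\infty|)$ discs, each of radius $\frac1{100}$ times the distance from its centre to the roots. The cell of $P$ is the sheet containing $P$ over the first of these discs that contains $x(P)$.

If $P$ and $P'$ have the same cell, then
\begin{equation}\label{samecell}
G_v(\mu_P-\mu_{P'},\mu_P-\mu_{P'})=O(\eps_v).
\end{equation}
Indeed, at finite places the measures are equal. At $\infty$ there is a coordinate disc $B'\subset C(\C)$, which we scale to have radius $1$, in which both measures have bounded density on circles of radius $\asymp1$ inside a fixed smaller disc. The trace and Poincar\'e inequalities give $|\int\phi\,d(\mu_P-\mu_{P'})|^2\ll\int_{B'}|\nabla\phi|^2$. Take $\phi=G_v(\mu_P-\mu_{P'},\cdot)$ and apply (G5) to get \eqref{samecell}.

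The \emph{type} of an orbit records, for each $v\in S$, the multiset of cells of its near points. Since $v_p(\Delta)\geq2$ for odd $p\in S$, the number of types is $\ll W(f)^A$ for some $A=A(g)$.

\subsection{Orbits of the same type repel}

For an effective divisor $E$ disjoint from $\iota E$, put
$$\Lambda_v(E):=G_v(\iota E,E)+\sum_{P\in E}\log|y(P)|_v.$$
For two such divisors with disjoint supports, put
$$\Psi_v(E,E'):=\tfrac38\left(\Lambda_v(E)+\Lambda_v(E')\right)+G_v(E,E').$$
By (G2) and the product formula, distinct orbits satisfy
\begin{equation}\label{global}
\sum_v\Psi_v(D,D')=\tfrac38\left(|D|^2+|D'|^2\right)-\langle D,D'\rangle.
\end{equation}
Write $\ell_v(D):=\sum_{P\in D}\log R_v(P)$, so that $\sum_v\ell_v(D)=e\eta(D)$. Put $b:=3g+3-7e$, which is positive.

\begin{lem}\label{local}
If $D\neq D'$ have the same type, then for every place $v$,
$$\Psi_v(D,D')\geq\frac b8\left(\ell_v(D)+\ell_v(D')\right)+\frac{7e^2-3e}{8}\log T_v-\frac5{96}\dd_v-O(\eps_v).$$
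\end{lem}

\begin{proof}
At $v=\infty$, dividing $x$ by $T$ and replacing $T_v$ by $1$ lowers both sides by $\frac18(3en-7e^2)\log T$. So we may assume that $T_v=1$.

Let $D_0,D_0'$ be the near parts of $D,D'$. A near point has $\log R_v=O(\eps_v)$. A far point has $\log|y|=\frac n2\log R_v+O(\eps_v)$, so Lemma \ref{star} gives
$$G_v(\iota P,P)+\log|y(P)|\geq g\log R_v(P)-O(\eps_v).$$
For every other term involving a far point use $G_v(P,Q)\geq-\frac12(\log R_v(P)+\log R_v(Q))-O(\eps_v)$. Since $\frac38(g-e+1)-\frac e2=\frac b8$, we obtain
$$\Psi_v(D,D')\geq\Psi_v(D_0,D_0')+\tfrac b8\left(\ell_v(D)+\ell_v(D')\right)-O(\eps_v).$$
It remains to prove that
\begin{equation}\label{neargoal}
\Psi_v(D_0,D_0')\geq-\tfrac5{96}\dd_v-O(\eps_v).
\end{equation}

\emph{Suppose that $v=p\notin S$.} The divisors $D_0,D_0'$ are defined over $\Q_p$, and $G_p(D_0,D_0')\geq0$ by (G3). The ring $\Z_p[x,y]/(y^2-f)$ is regular, so the ideal of the closure of $D_0$ is invertible. It therefore contains an element $\phi=\phi_0(x)+\phi_1(x)y$ which generates it at each of the finitely many closed points in the closure of $\iota D_0$. By (G3),
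$$G_p(\iota D_0,D_0)=-\sum_{P\in D_0}\log|\phi(\iota P)|.$$
For $P\in D_0$ we have $\phi(\iota P)=\phi(\iota P)-\phi(P)=-2\phi_1(x(P))y(P)$, whose absolute value is at most $|y(P)|$. Thus $\Lambda_p(D_0)\geq0$, and likewise for $D_0'$. As $\dd_p\geq0$, this gives \eqref{neargoal}.

\emph{Suppose that $v\in S$.} We replace points by the boundaries of their discs, a regularization familiar from equidistribution theory (e.g.\ \cite{frl}). Write $D_0=\sum P_a$ and $D_0'=\sum P_a'$, where $P_a$ and $P_a'$ have the same cell. Put $\nu:=\sum\mu_{P_a}$ and $\nu':=\sum\mu_{P_a'}$. With $x_a:=x(P_a)$, $s_a:=s_{P_a}$, and $w$ a root of $f$, put
$$\delta_{aa'}:=\max(|x_a-x_{a'}|,s_a,s_{a'}),\qquad\delta_{aw}:=\max(|x_a-w|,s_a).$$
Replacing any $P_a$ by $P_a'$ changes the logarithms of these numbers by $O(\eps_v)$.

Two applications of (G4) show that $G_v(P,Q)-G_v(\mu_P,\mu_Q)$ is at least the Green's function of $B(P)$ with pole $P$, evaluated at $Q$. In particular it is nonnegative. When $Q=\iota P$ and $P$ is in case (a), that Green's function equals $\frac12\log(s_P/\rho)+O(\eps_v)$. Since $\log|y|=\frac12\sum_w\log|x-w|$, we get in both cases
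$$G_v(\iota P_a,P_a)+\log|y(P_a)|\geq G_v(\iota\mu_{P_a},\mu_{P_a})+\tfrac12\sum_w\log\delta_{aw}-O(\eps_v).$$
Therefore
$$\Psi_v(D_0,D_0')\geq\tfrac38\left(G_v(\iota\nu,\nu)+G_v(\iota\nu',\nu')\right)+G_v(\nu,\nu')+\tfrac38\sum_{a,w}\log\delta_{aw}-O(\eps_v).$$

Split the pairing into even and odd parts, $G^\pm(\mu,\mu'):=\frac12(G_v(\mu,\mu')\pm G_v(\iota\mu,\mu'))$. The odd part equals $\frac14G_v(\mu-\iota\mu,\mu'-\iota\mu')$, so it is positive semidefinite by (G5). Its contribution to the last display is
$$\tfrac18\left(G^-(\nu,\nu)+G^-(\nu',\nu')\right)-\tfrac12G^-(\nu-\nu',\nu-\nu').$$
On measures of mass zero we have $G^-\leq G_v$, so this is at least $-O(\eps_v)$ by \eqref{samecell}. By (G1) the even part has kernel $-\frac12\log|x-x'|$. Hence each of $G^+(\nu,\nu)$, $G^+(\nu',\nu')$ and $G^+(\nu,\nu')$ is at least $-\frac12\sum_{a,a'}\log\delta_{aa'}-O(\eps_v)$, where the sum includes $a=a'$. We conclude that
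\begin{equation}\label{tree}
\Psi_v(D_0,D_0')\geq\tfrac38\sum_{a,w}\log\delta_{aw}-\tfrac78\sum_{a,a'}\log\delta_{aa'}-O(\eps_v).
\end{equation}

We estimate \eqref{tree} one scale at a time. For $0<\varrho<1$, form a graph whose vertices are the roots of $f$ and those $x_a$ with $s_a\leq\varrho$. Join two vertices when their distance is at most $\varrho$. Two vertices in the same component are at distance at most $\varrho$ if $v$ is finite, and at most $(n+e)\varrho$ if $v=\infty$. Let the component $\Gamma$ contain $j_\Gamma$ roots and $m_\Gamma$ of the $x_a$. Then, up to errors $O(\eps_v)$,
\begin{gather*}
-\sum_{a,w}\log\delta_{aw}=\int_0^1\sum_\Gamma m_\Gamma j_\Gamma\,\frac{d\varrho}\varrho,\qquad
-\sum_{a,a'}\log\delta_{aa'}=\int_0^1\sum_\Gamma m_\Gamma^2\,\frac{d\varrho}\varrho,\\
\dd_v=\int_0^1\sum_\Gamma j_\Gamma(j_\Gamma-1)\,\frac{d\varrho}\varrho.
\end{gather*}
So \eqref{neargoal} follows from \eqref{tree} and the inequality
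$$12m(3j-7m)\leq5j(j-1)\qquad(m,j\in\Z_{\geq0}).$$
For $j\leq2$ the left side is nonpositive. For $j=3$ and $j=4$ its maximum is $24$ and $60$, respectively. For $j\geq5$ it is at most $\frac{27}7j^2<4j^2\leq5j(j-1)$.
\end{proof}

\begin{prop}[Gap principle]\label{gap}
There is a $c_0=c_0(g)>0$ such that distinct orbits of the same type satisfy
$$\langle D,D'\rangle\leq\tfrac38\left(|D|^2+|D'|^2\right)-c_0\left(\eta(D)+\eta(D')\right).$$
\end{prop}

\begin{proof}
By Lemma \ref{local}, the quantity \eqref{global} is at least
$$\frac{be}8\left(\eta(D)+\eta(D')\right)-K\log T-O(1),\qquad K:=\frac5{96}n(n-1)-\frac{7e^2-3e}8.$$
We claim that $K\leq bg/4$. Indeed,
$$48\left(\tfrac14bg-K\right)=26g^2+31g-84eg+42e^2-18e.$$
For $e=1$ this is positive when $g\geq2$. For $e\geq2$ it increases with $g$ in the range $g\geq3e-2$, and at $g=3e-2$ it equals $3(8e-7)(e-2)\geq0$.

Our orbits are not small, so $g\log T\leq\frac{4g}{4g+1}e\eta(D)$, and likewise for $D'$. Thus \eqref{global} is at least $\frac{be}{8(4g+1)}(\eta(D)+\eta(D'))-O(1)$. Since $\eta\geq\log T$ and $T$ is large, the proposition follows.
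\end{proof}

\subsection{Points of very different heights: a Vojta inequality}

\begin{prop}\label{vojta}
There are constants $M$ and $c$, depending only on $g$, with the following property. Let $P_1,\ldots,P_M\in C(\Qbar)$ be affine points and put $\eta_i:=\eta(P_i)$. Let $a_1,\ldots,a_M\geq1$ be powers of $2$. Suppose that
$$\eta_1\geq c\log T,\qquad a_i\geq ca_{i+1}\quad(i<M),\qquad U\leq a_i^2\eta_i\leq2U\quad(i\leq M)$$
for some $U$. Then
$$\Big|\sum_ia_iP_i\Big|^2\leq1.05\,M\sum_ia_i^2\eta_i.$$
\end{prop}

\begin{proof}
Let $M$ be a large multiple of $10$, and put $N:=4.1M$ and $N_i:=Na_i^2$. Define $\sigma:C^M\to J$ by $\sigma(Q)=\sum a_iQ_i$. On $C^M$ consider the line bundles
$$H:=\sum_iN_i\,\mathrm{pr}_i^*(\infty),\qquad L:=H-\sigma^*(4\Theta).$$

\emph{Step 1: $L$ has many sections.} Let $\omega_1,\ldots,\omega_g$ be a basis of holomorphic differentials on $C(\C)$, orthonormal for $\frac{\sqrt{-1}}2\int\omega\wedge\overline{\omega'}$. Then $\beta:=\frac{\sqrt{-1}}{2g}\sum\omega_l\wedge\overline{\omega_l}$ is a positive volume form of mass $1$. For $Q\in C(\C)$ let $u(Q)\in\C^g$ be a unit vector proportional to $(\omega_l(Q))_l$. By orthonormality, $\int uu^*\beta=I_g/g$.

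Give $H$ a metric with Chern form $\sum N_i\,\mathrm{pr}_i^*\beta$, and give $\Theta$ a metric with translation-invariant Chern form. In coordinates $\xi_i$ on the tangent space at $(Q_i)\in C^M$ for which $c_1(H)$ is the hermitian form $N\sum|\xi_i|^2$, the form $c_1(L)$ is
$$N\sum_i|\xi_i|^2-4g\Big|\sum_i\xi_iu(Q_i)\Big|^2.$$
So the eigenvalues of $c_1(L)$ relative to $c_1(H)$ are $1$, repeated $M-g$ times, together with those of the $g\times g$ matrix
$$I_g-\frac{40}{41}\cdot\frac gM\sum_iu(Q_i)u(Q_i)^*.$$
This matrix is bounded in terms of $g$. With respect to $\beta^{\otimes M}$ it has mean $I_g/41$, and its entries have variance $O(1/M)$. By Chebyshev's inequality it is positive definite with determinant at least $50^{-g}$ outside a set of measure $O(1/M)$. Theorem \ref{morse} now shows that, for a suitable $M=M(g)$ and all sufficiently large $k$,
\begin{equation}\label{sections}
h^0(kL)\geq\tfrac12\,50^{-g}\prod_ikN_i\geq\tfrac12\,50^{-g}\,h^0(kH).
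\end{equation}
Fix this $M$ and such a $k$. The implied constants below depend only on $g$.

\emph{Step 2: a section of small height.} Let $\mathcal{R}$ be the coordinate ring over $\Q$ of $(C\setminus\{\infty\})^M$. Its subspace $V:=H^0(kH)$ has as a basis the monomials $\prod x_i^{p_i}y_i^{q_i}$ with $q_i\in\{0,1\}$ and $2p_i+nq_i\leq kN_i$.

Compose the polynomials representing $C\to J$ with the doubling forms $\log_2a_i$ times, and then with a system of addition forms not vanishing identically on the image. This represents $\sigma$ on a dense open set by elements $\phi_l\in\mathcal{R}$ of degree $O(a_1^2)$ with integer coefficients of logarithmic size $O(a_1^2\log T)$.

A section $\psi$ of $kL$ gives elements $F_l:=\psi\cdot\sigma^*z_l^k$ of $V$, which satisfy the linear equations
$$F_l\,\phi_{l'}^k=F_{l'}\,\phi_l^k\qquad\text{for all }l,l'.$$
Conversely every solution comes from a section, because the $\sigma^*z_l$ have no common zero. In the monomial basis these equations have integer coefficients of logarithmic size $O(ka_1^2\log T)$. By \eqref{sections}, the dimension of the solution space is at least a fixed positive proportion of the number of unknowns. Siegel's lemma therefore gives $\psi\neq0$ for which all the $F_l$ have integer coefficients of logarithmic size
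\begin{equation}\label{siegel}
\ll ka_1^2\log T\ll kU/c.
\end{equation}

\emph{Step 3: the index is small.} For large $c$ no $P_i$ is a Weierstrass point, so the $x_i$ are local coordinates at $P:=(P_1,\ldots,P_M)$. Let $\mathfrak{i}$ be the index of $\psi$ at $P$ with weights $kN_i$. Choose $l$ with $z_l(\sigma(P))\neq0$, so that $F_l$ also has index $\mathfrak{i}$.

Multiply together the $2^M$ conjugates of $F_l$ under the sign changes $y_i\mapsto\pm y_i$. The result is a nonzero polynomial in the $x_i$, with partial degrees at most $d_i:=2^{M-1}kN_i$ and height $O(kU/c)$. Its index at $(x(P_i))_i$ with weights $d_i$ is at least $2^{1-M}\mathfrak{i}$. Moreover $d_{i+1}\leq c^{-2}d_i$, $d_1\ll kU/c$, and $d_ih(x(P_i))\gg kU$. Lemma \ref{roth} applies with $\delta\asymp1/c$, and gives $\mathfrak{i}\ll c^{-1/2^{M-1}}$.

\emph{Step 4: the height of $\sigma(P)$.} Let $j$ be a multi-index realizing $\mathfrak{i}$, and write $\partial_j$ for the corresponding Taylor coefficient at $P$. By the minimality of $j$ and Leibniz's rule, $(\partial_jF_l)_l$ is a nonzero vector proportional to $(z_l(\sigma(P))^k)_l$. Its projective height is therefore $k\,h(\sigma(P))$.

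We bound this height by Cauchy's estimate. Let $Q$ be a conjugate of $P_i$, let $v$ be a place, and put $R:=R_v(Q)$. Consider the open disc about $x(Q)$ of radius $\vartheta^{\eps_v}|f(x(Q))|_v/R^{n-1}$, where $\vartheta>0$ is a small constant. On it the branch of $y$ through $Q$ is analytic, and every monomial $x^py^q$ with $2p+nq\leq kN_i$ has absolute value at most $(R\exp O(\eps_v))^{kN_i/2}$. By the product formula, minus the logarithm of the radius, summed over $v$ and averaged over $Q$, is $(n-1)\eta_i+O(1)$. Together with \eqref{siegel} this gives
$$k\,h(\sigma(P))\leq\frac12\sum_ikN_i\eta_i+O\Big(\frac{kU}c+\sum_ij_i\eta_i\Big).$$
Here $\sum j_i\eta_i\leq\mathfrak{i}\max_i(kN_i\eta_i)\ll\mathfrak{i}kU$. By \eqref{heights},
$$2|\sigma(P)|^2\leq2.05\,M\sum_ia_i^2\eta_i+O\left((c^{-1}+\mathfrak{i})U\right).$$
Taking $c$ large finishes the proof.
\end{proof}

\subsection{Conclusion: each cone contains few orbits of a given type}

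\begin{proof}[Proof of Theorem \ref{pointwise}]
There are $\ll W(f)^A$ types, so it suffices to show that each contains $O(\lambda^{r(f)})$ orbits. Fix a type. Since $\langle D,D'\rangle\geq-\frac12(|D|^2+|D'|^2)$, Proposition \ref{gap} shows that at most one of its orbits has $|D|^2<c_0\eta(D)$. Discard it. If $r(f)=0$ nothing remains. Otherwise the remaining orbits satisfy $|D|^2\asymp\eta(D)$ by \eqref{size}. So there is an $\alpha=\alpha(g)\in(0,\frac34)$ such that any two of them satisfy
$$\langle D,D'\rangle\leq\tfrac\alpha2\left(|D|^2+|D'|^2\right).$$
Choose $\kappa$ with $\max(\alpha,0.74)<\kappa<\frac34$, and then $\lambda$ with $(1-\kappa)^{-1/2}<\lambda<2$. By Theorem \ref{rogers} it suffices to show that a cone $\{\langle z,u\rangle\geq\sqrt\kappa\,|z|\}$ in $J(\Q)\otimes\R$ contains $O(1)$ of these orbits. Fix such a cone.

Choose $\delta>0$ with $\alpha(1+\delta)<\kappa$. If $m$ orbits $D_i$ in the cone have $X\leq|D_i|^2\leq(1+\delta)X$, then
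$$\kappa m^2X\leq\Big|\sum_iD_i\Big|^2\leq(m+\alpha m^2)(1+\delta)X,$$
and so $m\ll1$. Hence, for each integer $j\geq0$, the cone contains $O(1)$ orbits in the shell
$$4^{j/200}\log T\leq\eta(D)<4^{(j+1)/200}\log T.$$

It remains to bound the number of occupied shells. If it exceeds a suitable constant, we can find orbits $D_1,\ldots,D_M$ in shells $j_1<\cdots<j_M$ which are congruent modulo $200$, with $j_1$ and all the differences $j_{i+1}-j_i$ as large as we please in terms of $g$. Put $a_i:=2^{(j_M-j_i)/200}$ and $U:=4^{j_M/200}\log T$. Then $U\leq a_i^2\eta(D_i)\leq1.01\,U$. Since $g-e+1\geq\frac32e$ and $j_1$ is large, \eqref{size} gives $|D_i|^2\geq1.49\,e^2\eta(D_i)$. Projecting onto $u$, we find that
$$\Big|\sum_ia_iD_i\Big|^2\geq0.74\cdot1.49\,e^2M^2U>1.1\,e^2M^2U.$$
On the other hand, $\sum a_iD_i$ is $e$ times the average of $\sum a_iP_i$ over all choices of points $P_i\in D_i$. Proposition \ref{vojta} applies to each choice, so
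$$\Big|\sum_ia_iD_i\Big|^2\leq1.05\cdot1.01\,e^2M^2U<1.07\,e^2M^2U.$$
This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main} and its corollary}\label{mainproof}

\subsection{Small points are rare}

\begin{lem}\label{small}
Let $1\leq e\leq g/2$. The average over $\FT$ of the number of small unexpected points of degree $e$ is $O(T^{-1/5})$.
\end{lem}

\begin{proof}
We may average over the whole box $|c_i|\leq T^i$. There are $O(\log T)$ ranges $T^u\leq\mathsf{M}_T(P)<2T^u$ to consider, each with $e\leq u\leq g+\frac14$. Fix one. Let $\xi=x(P)$ have primitive minimal polynomial $\mathsf{m}\in\Z[X]$. The number $\mathsf{M}_T(P)$ is the Mahler measure of $\mathsf{m}(TX)$, so the coefficient of $X^j$ in $\mathsf{m}$ is $O(T^{u-j})$. The number of possible $\xi$ is thus
\begin{equation}\label{xcount}
\ll T^{(e+1)u-e(e+1)/2}.
\end{equation}

Fix $\xi$, put $K:=\Q(\xi)$, and fix the coefficients of $x^j$ in $f$ for $j>g$. This leaves $\asymp\prod_{j=0}^gT^{n-j}$ polynomials. We count those for which $f(\xi)=y^2$ with $y\in K$. Suppose there is one, say $f_0(\xi)=y_0^2$.

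Let $\mathfrak{v}$ be a place of $K$ above $v$, with absolute value extending $|\cdot|_v$ and with local degree $n_{\mathfrak{v}}$. Put $R_{\mathfrak{v}}:=\max(T_v,|\xi|_{\mathfrak{v}})$. Any other solution satisfies
$$|y-y_0|_{\mathfrak{v}}\,|y+y_0|_{\mathfrak{v}}=|(f-f_0)(\xi)|_{\mathfrak{v}}\leq\rho_{\mathfrak{v}}^2,\qquad\rho_{\mathfrak{v}}^2:=(2g+2)^{\eps_v}T_v^{g+1}R_{\mathfrak{v}}^g.$$
So $y$ is within $\rho_{\mathfrak{v}}$ of $y_0$ or of $-y_0$. At a finite place with $R_{\mathfrak{v}}=1$ both are true, because $y$ and $y_0$ are integral there. The other places are infinite or divide the leading coefficient of $\mathsf{m}$, so there are $T^{o(1)}$ patterns of signs.

For each pattern the number of $y$ is $\ll\prod_{\mathfrak{v}}\rho_{\mathfrak{v}}^{n_{\mathfrak{v}}}$. Indeed, suppose there are $Y\geq2$ of them, and fix an infinite place $\mathfrak{v}$. By the pigeonhole principle two of them satisfy $|y-y'|_{\mathfrak{v}}^{n_{\mathfrak{v}}}\ll\rho_{\mathfrak{v}}^{n_{\mathfrak{v}}}/Y$, and the product formula for $y-y'$ gives the claim. Hence $f(\xi)$ takes at most $T^{(e(g+1)+ug)/2+o(1)}$ square values.

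Two of our polynomials with the same value at $\xi$ differ by $\mathsf{m}q$, where $q\in\Z[X]$ has degree at most $g-e$. By multiplicativity of Mahler measure, the coefficient of $X^j$ in $q$ is $O(T^{n-u-j})$. These exponents are positive, so there are $\ll\prod_{j=0}^{g-e}T^{n-u-j}$ choices for $q$.

Multiply the last two counts by \eqref{xcount} and divide by $\prod_{j=0}^gT^{n-j}$. The range contributes at most $T^{-E(u)+o(1)}$ to the average, where
$$E(u)=\tfrac12e(g+1)+e^2+u\left(\tfrac12g-2e\right).$$
This function is linear in $u$, with $E(0)>1$ and
$$E\left(g+\tfrac14\right)=\tfrac12(g-e)(g-2e)+\tfrac18g\geq\tfrac14.$$
So $E(u)\geq\frac14$ in every range, and the lemma follows.
\end{proof}

\subsection{There are few types on average}

\begin{lem}\label{moments}
For every $B>0$ we have $\Avg_{f\in\FT}(W(f)^B)\ll_B1$.
\end{lem}

\begin{proof}
By Cauchy--Schwarz we may treat the two factors of $W$ separately. As a polynomial in $c_n$, the discriminant has degree $2g$ and leading coefficient $\pm n^n$. So the proportion of $f$ with $|\Delta|\leq\exp(-Y)T^{n(n-1)}$ is $\ll\exp(-Y/2g)+T^{-n}$. Since $1\leq|\Delta|\ll T^{n(n-1)}$, this handles the second factor.

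Let $\rho(q)$ be the density of coefficient vectors modulo $q$ for which $q\mid\Delta$. The same observation, applied $p$-adically, gives $\rho(p^k)\ll p^{-k/2g}$. Also $\rho(p^2)\ll p^{-2}$, because $\Delta$ is a squarefree polynomial in the $c_i$.

Write $\Delta^\flat$ as a product of blocks of the form $p^2$ or $p^3$. At most $O(1)$ blocks exceed $T^{1/2}$, and the others can be grouped into $O(1)$ powerful numbers of size at most $T$. Since $\tau$ is submultiplicative, there is a $B'$ depending on $B$ and $g$ such that
$$\tau(\Delta^\flat)^B\ll_B\sum_{\substack{q\leq T\text{ powerful}\\ q\mid\Delta}}\tau(q)^{B'}.$$
Every side of the box has length at least $T$. So the average of the right side is
$$\ll\prod_p\Big(1+\sum_{k\geq2}(k+1)^{B'}\rho(p^k)\Big)=\prod_p\left(1+O_B(p^{-2})\right)\ll_B1.\qedhere$$
\end{proof}

\subsection{Averaging}

\begin{proof}[Proof of Theorem \ref{main}]
It suffices to treat each degree $e\leq d$. We have $g\geq\max(2,3e-2)\geq2e$. By \eqref{xcount} each curve has at most $T^{O(1)}$ small points of degree $e$. Lemma \ref{small} therefore shows that the $s$-th moment of the number of small unexpected points tends to $0$ if $s>1$ is close enough to $1$.

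Take $s$ so close to $1$ that also $\lambda^s<2$, and define $q>1$ by $\lambda^{sq}=2$. By Theorem \ref{pointwise} and H\"older's inequality, the $s$-th moment of the number of remaining points is
$$\ll\Big(\Avg_{f\in\FT}2^{r(f)}\Big)^{1/q}\Big(\Avg_{f\in\FT}W(f)^{Asq/(q-1)}\Big)^{1-1/q}.$$
This is bounded, by Theorem \ref{bg} and Lemma \ref{moments}.
\end{proof}

\subsection{Curves with infinitely many unexpected points}

Let $d\geq2$ and $g=2d-1$. Choose a monic separable $q\in\Z[x]$ of degree $d-1$, and put $p:=xq+m$ with $m\in\Z$. For all but finitely many $m$, the monic polynomial $f:=q(p^3-2q^3)$ of degree $2g+1$ is separable. The elliptic curve $Y^2=X^3-2$ has infinitely many rational points $(X,Y)$. For each of them, a root $\xi$ of $p-Xq$ gives an unexpected point $(\xi,Yq(\xi)^2)$ of degree at most $d$ on $y^2=f(x)$, and $\xi$ determines $X$. Translating and rescaling $x$ puts this curve in our family. So $N_d$ takes the value $\infty$ in genus $2d-1$.

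\begin{proof}[Proof of Corollary \ref{quadratic}]
For $g\geq4$ apply Theorem \ref{main} with $d=2$. For $g=2$ and $g=3$ it suffices to give one curve with $N_2=\infty$, since each curve has only finitely many rational points. For $g=3$ we have just done so. For $g=2$, every nonzero element of $J(\Q)$ is the class of a sum of at most two unexpected points of degree at most $2$. Any curve of positive rank therefore works, for instance $y^2=x(x-1)(x-2)(x-5)(x-6)$ \cite{gordongrant}.
\end{proof}

\end{document}
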